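\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\PL}{\mathsf{PL}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\dkt}{d_{\mathsf{KT}}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Learning Arbitrary Mixtures of Mallows and Plackett--Luce Models\\ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

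\begin{document}
\maketitle

\begin{abstract}
Mixtures of Mallows or Plackett--Luce models are the standard description of rankings drawn from a heterogeneous population. The known general algorithms for Mallows mixtures take time at least exponential in the number of components. We show that every mixture of $k$ such models on $n$ alternatives can be learned to total variation distance $\varepsilon$ in time $\exp(\operatorname{polylog}(nk/\varepsilon))$. No condition is placed on the weights, the separation or the noise parameters, which may be unknown and distinct, and both kinds of component may occur in one mixture. The guarantee is agnostic: for any distribution of the data, the Hellinger error is at most a constant times that of the best $k$-mixture, plus $\varepsilon$. For Plackett--Luce mixtures, quasi-polynomial complexity is necessary in the statistical query model. The algorithm locates each component roughly by list decoding, and then corrects all of them in one convex program built from small groups of comparisons.
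\end{abstract}

\section{Introduction}

Voters, customers and annotators who rank the same alternatives seldom share one preference. Their rankings are therefore commonly modeled by a \emph{mixture}, with one simple distribution on permutations for each type of respondent \cite{Mar95,GM08}. A diverse population calls for many types. This paper asks whether a mixture of rankings can still be learned efficiently when the number of components is large.

\subsection{Ranking mixtures and related work}

Let $\cS_n$ be the set of permutations of $[n]$, where $\sigma(a)$ is the position of item $a$. Two families of components are in wide use.

The \emph{Mallows model} $M(\pi,\phi)$ \cite{Mal57} has a central permutation $\pi\in\cS_n$ and a noise parameter $\phi\in[0,1]$. It gives $\sigma$ probability proportional to $\phi^{\dkt(\sigma,\pi)}$, where $\dkt$ counts the pairs that $\sigma$ and $\pi$ order differently.

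The \emph{Plackett--Luce model} $\PL(\theta)$ \cite{Luc59,Pla75} has item weights $\theta\in(0,\infty)^n$. It fills the positions from the top, each time choosing a remaining item with probability proportional to its weight.

By a \emph{ranking $k$-mixture} we mean any distribution
\begin{equation}\label{eq:mix}
\cM=\sum_{i=1}^k w_iP_i,\qquad\text{each $P_i$ a Mallows or a Plackett--Luce model on $\cS_n$.}
\end{equation}

For Mallows components, Awasthi et al.\ \cite{ABSV14} solved the case $k=2$. Liu and Moitra \cite{LM18} learn the parameters in time $n^{\operatorname{poly}(k)}$, provided that $n\ge 10k^2$, no weight is too small, and the components are separated from each other and from the uniform distribution. Mao and Wu \cite{MW22} reduce the dependence of the sample size on $n$ to $\log n$ when the noise parameter is common and known, at a cost doubly exponential in $k$. They name distinct noise parameters and the Plackett--Luce model as open directions. De, O'Donnell and Servedio \cite{DOS18} achieve time $n^{O(\log k)}$ for several known noise distributions that are invariant under conjugation. The Mallows noise is not of this kind, and they leave it open.

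For Plackett--Luce components, the literature contains identifiability theorems \cite{ZPX16,ZZLL22}, moment methods for two components \cite{ZPX16}, and spectral and EM methods \cite{NZ23}. For neither family are we aware of a published algorithm that learns all $k$-mixtures in time subexponential in $k$.

For large $k$, the goal has to be chosen with care. Estimating the components of a Mallows mixture can require a sample of size exponential in $k$ \cite{LM18}, and in both families the parameters need not be identifiable \cite{CDKL15,ZPX16}. These obstacles do not apply to learning the \emph{distribution}, which is our goal.

\subsection{Major contributions}

\begin{theorem}[Informal statement of Theorem~\ref{thm:main}]\label{thm:informal}
Every ranking $k$-mixture can be learned to total variation distance $\varepsilon$ with time and sample size $\exp(O(\log^7(nk/\varepsilon)))$. For Mallows mixtures the bound is $\exp(O(\log^4(nk/\varepsilon)))$.

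More generally, given observations from an arbitrary distribution $p$ on $\cS_n$, the algorithm returns $q$ with
\[
H(p,q)\le 82\,\inf_{\cM}H(p,\cM)+\varepsilon,
\]
where $H$ is the Hellinger distance and $\cM$ ranges over ranking $k$-mixtures.
\end{theorem}

The algorithm is told only $n$, $k$ and $\varepsilon$. Its output can be evaluated and sampled within the same time bound, but it is not in general of the form \eqref{eq:mix}. For Mallows components with noise parameters bounded away from $1$, it can be taken to be a Mallows mixture with quasi-polynomially many components (Corollary~\ref{cor:proper}).

For Plackett--Luce mixtures there is evidence that polynomial time is impossible: any statistical query algorithm has complexity $n^{\Omega(\log k)}$ when $k\le 2^{\sqrt n}$ (Proposition~\ref{prop:sq}).

\subsection{Rough location and groups of pairwise comparisons}

The algorithms of \cite{LM18,MW22} rest on test functions that detect one component and cancel the others. The signal that survives the cancellation is at least exponentially small in $k$. We never cancel components.

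Instead, we fix one component $P$ and treat the rest of the data as outliers. One cannot hope to estimate $P$ accurately in this way. We show that one can still find a quasi-polynomial list of models, one of which, $Q$, is at polylogarithmic distance from $P$ in a suitable parameter metric. The distributions $P$ and $Q$ may be almost mutually singular. Nevertheless, $\sqrt{P/Q}$ is well approximated by a polynomial of polylogarithmic degree. For the Mallows model, its monomials are the groups of pairwise comparisons of \cite{MW22}. For the Plackett--Luce model, the same holds for a latent sequence of independent draws that generates the ranking.

It follows that the whole mixture is close to a sum, over the list, of $Q$ times a sum of squares of polynomials. Such distributions form a convex set of quasi-polynomial dimension, over which we maximize the likelihood.

\subsection{Relation to work on Gaussian mixtures and list decoding}

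Coarse clustering followed by a low-degree expansion underlies the quasi-polynomial algorithm of Diakonikolas and Kane for spherical Gaussian mixtures \cite{DK20}. List-decodable mean estimation was introduced in \cite{CSV17} and extended to higher moments in \cite{KS17,DKS18}. Our decoder is a variant of the difference-of-pairs method of \cite{DKKPP22}. Moment certificates for bounded test vectors appear in \cite{CLM20}, and we use the certifiability theorem of \cite{DHPT25} as a black box. Densities given by positive semidefinite forms are studied in \cite{RC21}, and the Hellinger robustness of maximum likelihood over convex models in \cite{BB18}.

The difficulty with rankings is that the coordinates are dependent, and the dependence is governed by the unknown parameters. Sections~\ref{sec:mallows} and~\ref{sec:pl} supply the structure needed to overcome this, uniformly over each family.

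\subsection{Organization}

Section~\ref{sec:frame} develops the general method and states the main theorem. Sections~\ref{sec:mallows} and~\ref{sec:pl} treat Mallows and Plackett--Luce components. Section~\ref{sec:discuss} discusses what remains open, and Section~\ref{sec:proofs} contains the deferred proofs.

\subsection{Notation}

For nonnegative vectors, put $H(P,Q)=\|\sqrt P-\sqrt Q\|_2$. The function $H^2$ is jointly convex and does not increase under a map of the sample space. For probability distributions, $\TV\le H\le\sqrt{2\TV}$. We write $\sigma\|_J:J\to[|J|]$ for the relative order of $J$ under $\sigma$, and $\theta(J)=\sum_{a\in J}\theta_a$. A permutation is also viewed as the vector $(\sigma(a))_{a\in[n]}$.

Throughout, $n\ge2$, $\gamma\in(0,1/4]$ is a parameter, and
\[
L\triangleq\log(n/\gamma).
\]
The letters $C,c$ and the symbols $O(\cdot)$, $\lesssim$ involve only positive absolute constants. Running times count operations on real numbers and include the drawing of observations. As is customary, we ignore numerical precision and treat bounded convex programs as solved exactly in time polynomial in their size.

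\section{Learning a mixture one component at a time}\label{sec:frame}

\subsection{Frames}

We first describe the convex sets over which the likelihood is maximized.

\begin{definition}
A \emph{frame} consists of a finite set $\Omega$, a map $\Pi:\Omega\to\cS_n$, and functions $f_1,\dots,f_D:\Omega\to\R$. Its \emph{family} $\cQ$ is the convex hull of the laws of $\Pi(z)$, where $z$ has mass function $f^2$ and $f$ is a unit vector in the span of the $f_i$.

For an event $\mathcal E\subset\cS_n$, let $A(\mathcal E)$ be the matrix with entries $\sum_{z:\Pi(z)\in\mathcal E}f_i(z)f_j(z)$. The frame has \emph{cost} at most $T$ if $D\le T$ and $A(\mathcal E)$ can be computed in time $T$ for every event of the form ``the ranking begins with $a_1,\dots,a_r$'', where $0\le r\le n$.
\end{definition}

The case $r=0$ gives the Gram matrix, so we may pass to an orthonormal basis. Then
\[
\cQ=\{q_\rho:\rho\text{ positive semidefinite},\ \tr\rho=1\},\qquad q_\rho(\sigma)=\tr\big(\rho A(\{\sigma\})\big).
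\]
Each $q_\rho$ can be evaluated, and sampled one position at a time, in time polynomial in $n$ and $T$.

The \emph{union} of several frames is formed on the disjoint union of their sets $\Omega$. Its family contains all mixtures of members of their families, and its cost is polynomial in the sum of their costs.

We will use the following observation. If $\nu$ is a distribution on $\Omega$ and $\|f-\sqrt\nu\|_2\le\gamma$, then $f/\|f\|_2$ is within $2\gamma$ of $\sqrt\nu$. Hence
\begin{equation}\label{eq:obs}
\|f-\sqrt\nu\|_2\le\gamma\text{ for some $f$ in the span}\quad\Longrightarrow\quad\min_{q\in\cQ}H(q,\nu\circ\Pi^{-1})\le2\gamma .
\end{equation}

\begin{lemma}\label{lem:fit}
Given a frame of cost $T$, a number $\eta\in(0,1/2]$, and observations from any distribution $p$, one can compute in time $\operatorname{poly}(n,T,1/\eta)$ a distribution $q$ such that, with probability at least $1-\eta$,
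\[
H(p,q)\le2\min_{q'\in\cQ}H(p,q')+2\sqrt\eta .
\]
\end{lemma}

\subsection{List decoding}

Given $s\in[0,\infty)^D$ and $\Lambda>0$, define
\[
V(s,\Lambda)=\Big\{v\in[-1,1]^D:\sum_i s_iv_i^2\le\Lambda\Big\},\qquad \|x\|_V=\max_{v\in V}\ip xv .
\]
For polynomials $F,G$ in $v$, we write $F\preceq G$ \emph{in degree $2r$} if $G-F$ is a sum of terms of degree at most $2r$, each a square times a (possibly empty) product of the polynomials $1-v_i^2$ and $\Lambda-\sum_is_iv_i^2$. This implies $F\le G$ on $V$, and it is a semidefinite constraint of size $(2D)^{O(r)}$ on the coefficients. By telescoping, bounds $0\preceq F_i\preceq c_i$ by constants can be multiplied, and their degrees add.

We fix $m=\lceil C_0L\rceil$ for a large absolute constant $C_0$. The degree is $2m$ unless stated otherwise.

\begin{proposition}\label{prop:list}
Let $P$ and $p$ be finitely supported distributions on $[0,n]^D$, where $D\le n$. Suppose that $\gamma P^*\le p$ for some distribution $P^*$ with $\TV(P^*,P)\le1/2$. Suppose also that, for given $V=V(s,\Lambda)$ and $B\ge1$, independent $X,X'\sim P$ satisfy
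\[
\E\ip{X-X'}{v}^{2m}\preceq B^{2m}.
\]
Then from observations of $p$ one can compute in time $e^{O(L^3)}$ a list that, with probability at least $1-e^{-m}$, contains a vector $\hat\mu$ with $\|\hat\mu-\E X\|_V\le CB$.
\end{proposition}

Plackett--Luce models involve events of very small probability, so Euclidean accuracy is not enough for them. Applying Proposition~\ref{prop:list} repeatedly, with $s$ equal to the current estimate, gives accuracy in Hellinger distance.

\begin{lemma}\label{lem:cat}
Let $P=\mu_1\otimes\dots\otimes\mu_d$ be a product distribution on alphabets of total size at most $n$. Suppose that $\gamma P^*\le p$ for some $P^*$ with $\TV(P^*,P)\le1/2$. From observations of $p$ one can compute in time $e^{O(L^4)}$ a list that, with probability $1-O(Le^{-m})$, contains a tuple of distributions $(s_1,\dots,s_d)$ with $\sum_jH^2(\mu_j,s_j)\lesssim L^2$.
\end{lemma}

\subsection{The main theorem}

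\begin{definition}
A distribution $P$ is \emph{$\gamma$-present} in $p$ if $\gamma P^*\le p$ for some distribution $P^*$ with $\TV(P^*,P)\le0.005$. A frame \emph{covers} $P$ if its family contains some $q$ with $H(P,q)\le4\gamma$.
\end{definition}

Theorems~\ref{thm:mallows} and~\ref{thm:pl} below construct frames that cover a $\gamma$-present Mallows or Plackett--Luce model, whatever the rest of $p$ may be. They imply our main result.

\begin{theorem}\label{thm:main}
There is an algorithm that takes $n$, $k$, $\varepsilon\in(0,1/2]$ and i.i.d.\ observations from an arbitrary distribution $p$ on $\cS_n$, runs in time $\exp(O(\log^7(nk/\varepsilon)))$, and returns a distribution $q$ such that, with probability at least $1-\varepsilon$,
\[
\TV(p,q)\le H(p,q)\le82\,\OPT+\varepsilon .
\]
Here $\OPT$ is the infimum of $H(p,\cM)$ over ranking $k$-mixtures $\cM$. The distribution $q$ can be evaluated and sampled within the same time bound. If $\OPT$ is defined using Mallows mixtures only, the exponent $7$ can be replaced by $4$.
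\end{theorem}

\begin{proof}
Set $\gamma=c\varepsilon^2/k$ with $c$ small, so that $L\lesssim\log(nk/\varepsilon)$. Run the algorithms of Theorems~\ref{thm:mallows} and~\ref{thm:pl} independently $\lceil\log_2(2k/\varepsilon)\rceil$ times, omitting the second in the Mallows case. Apply Lemma~\ref{lem:fit} with $\eta=\varepsilon^2/16$ to the union of the resulting frames. The running time is as claimed.

Fix a mixture \eqref{eq:mix} with $h\triangleq H(p,\cM)\le\OPT+\varepsilon/400$. With probability at least $1-\varepsilon/2$, the union covers every $P_i$ that is $\gamma$-present in $p$. We bound the total weight $w_0$ of the other components.

If the measure $\min\{p/(2\gamma),P_i\}$ has mass at least $0.995$, then normalizing it shows that $P_i$ is $\gamma$-present. Otherwise $P_i\{p<2\gamma P_i\}\ge0.005$. If in addition $w_i\ge8\gamma$, this event is contained in $\mathcal E=\{p\le\cM/4\}$. On $\mathcal E$ we have $(\sqrt\cM-\sqrt p)^2\ge\cM/4$, so $\cM(\mathcal E)\le4h^2$. Therefore
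\[
w_0\le8k\gamma+200\,\cM(\mathcal E)\le8k\gamma+800h^2 .
\]

Replace each $\gamma$-present component by its approximation in $\cQ$, and each other component by any member of $\cQ$. The result $q'$ lies in $\cQ$. By joint convexity, $H^2(\cM,q')\le16\gamma^2+2w_0$. Hence $H(p,q')\le41h+C\sqrt{k\gamma}$, and Lemma~\ref{lem:fit} completes the proof.
\end{proof}

\section{Mallows components}\label{sec:mallows}

\begin{theorem}\label{thm:mallows}
From $n$, $\gamma$ and observations of $p$, one can construct in time $e^{O(L^4)}$ a frame of cost $e^{O(L^4)}$ with the following property. Each Mallows model that is $\gamma$-present in $p$ is covered with probability at least $1/2$.
\end{theorem}

Let $\delta=1/\lceil n^3/\gamma^2\rceil$, and call the multiples of $\delta$ in $(0,1)$ the \emph{grid}. Round $\phi$ down to the grid, or up to $\delta$ if $\phi<\delta$. This changes $M(\pi,\phi)$ by at most $\gamma^2$ in total variation (Section~\ref{sec:facts}). The algorithm tries every grid value, so we may treat the rounded $\phi$ as known. Put $\beta=\log(1/\phi)$, and note that $\beta\lesssim L$.

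The right measure of distance between two central permutations turns out to be $\beta\|\pi-\hat\pi\|_2$, at every noise level.

\subsection{Locating the central permutation}

A random vector $Y$ is \emph{$s$-subgaussian} if $(\E|\ip{Y-\E Y}{v}|^r)^{1/r}\le s\sqrt r\,\|v\|_2$ for all $v$ and all $r\ge1$. We use the following result.

\begin{theorem}[{\cite[Theorem 1.6]{DHPT25}}]\label{thm:dhpt}
There is an absolute constant $C$ such that, for every $s$-subgaussian vector $Y$ and every even $r$, the polynomial $(Cs\sqrt r)^r\|v\|_2^r-\E\ip{Y-\E Y}{v}^r$ is a sum of squares.
\end{theorem}

The next lemma shows that the vector of positions behaves like a subgaussian location model.

\begin{lemma}\label{lem:pos}
Let $\sigma\sim M(\pi,\phi)$ with $\phi$ in the grid, and put $\kappa=\min\{1,\beta n\}$.
\begin{enumerate}
\item[(a)] There is a $(CL\kappa/\beta)$-subgaussian vector $Y\in[n]^n$ with $\p\{Y\ne\sigma\}\le1/(4n^2)$.
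\item[(b)] We have $\E\sigma(a)=\psi(\pi(a))$ for a function $\psi$ with $\psi(j+1)-\psi(j)\ge c\kappa$ for all $j<n$.
\end{enumerate}
\end{lemma}

\subsection{Expansion in groups of pairwise comparisons}

\begin{lemma}\label{lem:expand}
Let $P=M(\pi,\phi)$ and $Q=M(\hat\pi,\phi)$ with $\phi\in(0,1)$, and put $\Delta=\beta\|\pi-\hat\pi\|_2$. There is a polynomial $F$ of degree $O(\Delta^2+\log(1/\gamma))$ in the comparisons $\1\{\sigma(a)<\sigma(b)\}$ such that
\[
\big\|F\sqrt Q-\sqrt P\big\|_2\le\gamma .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:mallows}]
Let $P=M(\pi,\phi)$ be the rounded model, and take $Y$ from Lemma~\ref{lem:pos}. The law of $Y$ is within total variation distance $0.005+\gamma^2+1/16\le1/2$ of $P^*$. By Theorem~\ref{thm:dhpt} applied to $Y-Y'$, the moment condition of Proposition~\ref{prop:list} holds with $V$ the Euclidean unit ball and $B=CL^{3/2}\kappa/\beta\ge1$. Since $\|\E Y-\E\sigma\|_2\le1$, we obtain a list that contains, with probability at least $1/2$, a vector $\hat\mu$ with
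\[
\|\hat\mu-\psi\circ\pi\|_2\lesssim L^{3/2}\kappa/\beta .
\]

Let $\hat\pi$ sort the items by increasing $\hat\mu$. As $\psi$ is increasing, $\psi\circ\hat\pi$ is the rearrangement of $\psi\circ\pi$ closest to $\hat\mu$. Thus $c\kappa\|\hat\pi-\pi\|_2\le\|\psi\circ\hat\pi-\psi\circ\pi\|_2\le2\|\hat\mu-\psi\circ\pi\|_2$, that is,
\begin{equation}\label{eq:center}
\beta\|\hat\pi-\pi\|_2\lesssim L^{3/2}.
\end{equation}

For each grid value $\phi$ and each $\hat\pi$ obtained from its list, form a frame with $\Omega=\cS_n$ and $\Pi$ the identity. Its functions are $\sqrt{M(\hat\pi,\phi)}$ times the products of at most $\ell=\lceil CL^3\rceil$ comparisons. Return the union of these frames. It covers the original model by \eqref{eq:center}, Lemma~\ref{lem:expand} and \eqref{eq:obs}, because rounding costs at most $\sqrt2\gamma$ in Hellinger distance.

It remains to bound the cost. The probability of a prefix is explicit, and given the prefix, the remaining items follow a Mallows model. An entry of $A(\mathcal E)$ depends on the joint law of the positions of at most $4\ell$ of these items. This law is computed in time $n^{O(\ell)}=e^{O(L^4)}$ by following the repeated insertion process of Section~\ref{sec:facts} and recording only the current positions of those items.
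\end{proof}

At moderate noise levels, the central permutations can be listed exactly.

\begin{corollary}\label{cor:proper}
Let $t\ge1$. In time $e^{O(t^2L^4)}$ one can compute a list of permutations that contains, with probability at least $1/2$, the center of any given $\gamma$-present Mallows model with $\phi\le1-1/t$.

If $\OPT$ is defined using mixtures of such models, then Theorem~\ref{thm:main} holds with $q$ a Mallows mixture. The running time and the number of components of $q$ are $\exp(O(t^2\log^4(nk/\varepsilon)))$.
\end{corollary}

\begin{proof}
After rounding, $\beta\ge1/t$. By \eqref{eq:center} and identity \eqref{eq:spearman} below, $\dkt(\pi,\hat\pi)\le\|\pi-\hat\pi\|_2^2/2\lesssim t^2L^3$. List the $n^{O(t^2L^3)}$ permutations within this distance of each $\hat\pi$. For the second claim, use one frame with the single function $\sqrt{M(\pi',\phi)}$ for each listed $\pi'$ and each grid value $\phi$. The proof of Lemma~\ref{lem:fit} adds only the uniform distribution, which is a Mallows model.
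\end{proof}

\section{Plackett--Luce components}\label{sec:pl}

\begin{theorem}\label{thm:pl}
From $n$, $\gamma$ and observations of $p$, one can construct in time $e^{O(L^7)}$ a frame of cost $e^{O(L^7)}$ with the following property. Each Plackett--Luce model that is $\gamma$-present in $p$ is covered with probability at least $1/2$.
\end{theorem}

The weights of $P=\PL(\theta)$ may be spread over as many as $n$ scales, and ratios between distant scales cannot be estimated. We therefore work with overlapping windows of nearby scales.

\subsection{A representation by independent draws}

Fix $K=\lceil C_1L\rceil$ with $C_1$ a large absolute constant. A \emph{layering} is an ordered partition $J_1,J_2,\dots$ of $[n]$, with an \emph{anchor} $a_j\in J_j$ and an integer $\hat g_j\in[n]$ for each layer. Its \emph{windows} are $U_j=J_j\cup\dots\cup J_{j+K-1}$, where layers beyond the last are empty. Put
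\[
g_j=\theta(U_j)/\theta_{a_j},\qquad x_j(a)=\1\{a\in U_j\}\,\theta_a/\theta(U_j).
\]
The layering is \emph{valid} if, for every $j$:
\begin{itemize}
\item $0.4\,\theta_{a_j}\le\theta_b\le1.1\,\theta_{a_j}$ for all $b\in J_j$;
\item $\theta_b\le\theta_{a_j}/2$ for all $b$ in later layers;
\item $g_j/10\le\hat g_j\le4g_j$.
\end{itemize}

\begin{lemma}\label{lem:layer}
Suppose that $\TV(P^*,P)\le0.005$. From $N_0=O(L)$ observations of $P^*$, one can compute in polynomial time a layering that is valid with probability at least $0.99$.
\end{lemma}

For a string $z$ with letters in $[n]$, let $\Pi(z)$ rank the items by their first appearance in $z$ followed by $1,2,\dots,n$.

\begin{lemma}\label{lem:rep}
For a valid layering, put $\tau_j=K\hat g_j$ and $\nu=x_1^{\otimes\tau_1}\otimes x_2^{\otimes\tau_2}\otimes\cdots$. Then $\TV(\nu\circ\Pi^{-1},P)\le\gamma^2$.
\end{lemma}

\subsection{Locating and expanding the latent distribution}

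The string $z$ is not observed. Even so, its distribution can be located.

\begin{lemma}\label{lem:window}
Suppose that $P$ is $\gamma$-present in $p$ and that a valid layering is given. In time $e^{O(L^6)}$ one can compute a list that, with probability at least $0.9$, contains a tuple of distributions $(\hat x_j)_j$ with
\[
\sum_j\tau_jH^2(x_j,\hat x_j)\lesssim L^6 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:pl}]
Each observation of $p$ may be regarded as coming from $P^*$ with probability $\gamma$. Draw $\lceil10\gamma^{-N_0}\rceil$ batches of size $N_0$. With probability at least $1-e^{-10}$, some batch comes entirely from $P^*$. Apply Lemma~\ref{lem:layer} to every batch, and Lemma~\ref{lem:window}, with fresh observations, to every layering obtained. A branch on which some step is undefined is discarded.

Each candidate defines a product distribution $\hat\nu=\bigotimes_j\hat x_j^{\otimes\tau_j}$ on $\Omega=[n]^T$, where $T=\sum_j\tau_j\le Kn^2$. Write $\hat\nu_t$ for its $t$th marginal. Form the frame with the map $\Pi$ and the functions
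\[
z\longmapsto\1\{z_S=y\}\prod_{t\notin S}\sqrt{\hat\nu_t(z_t)},\qquad S\subset[T],\quad |S|\le\ell\triangleq\lceil CL^6\rceil,\quad y\in[n]^S .
\]
Return the union of these frames.

Each frame has $e^{O(L^7)}$ functions, and each function is a product over $t$. Whether $\Pi(z)$ begins with $a_1,\dots,a_r$ is decided by reading $z$ while remembering how many of these items have appeared, or that the order has been violated. So $A(\mathcal E)$ is computed by dynamic programming, and the cost is $e^{O(L^7)}$.

With probability at least $1/2$, some candidate comes from a valid layering and satisfies $R\triangleq\sum_tH^2(\nu_t,\hat\nu_t)\lesssim L^6$. For this candidate, write $\sqrt{\nu_t}=\alpha_t\sqrt{\hat\nu_t}+e_t$ with $e_t\perp\sqrt{\hat\nu_t}$. Then
\[
b_t\triangleq\|e_t\|_2^2=1-\alpha_t^2\le2(1-\alpha_t)=H^2(\nu_t,\hat\nu_t).
\]
Expand $\sqrt\nu=\bigotimes_t\sqrt{\nu_t}$ according to the set $S$ of coordinates at which $e_t$ is chosen. The terms are orthogonal, and those with $|S|\le\ell$ lie in the span of the frame. The others have total squared norm
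\[
\sum_{|S|>\ell}\ \prod_{t\in S}b_t\prod_{t\notin S}(1-b_t)\le2^{-\ell}\prod_t(1+b_t)\le2^{-\ell}e^R\le\gamma^2 .
\]
By \eqref{eq:obs} and Lemma~\ref{lem:rep}, the frame covers $P$.
\end{proof}

\subsection{A statistical query lower bound}

A statistical query algorithm with tolerance $\tau$ accesses $p$ only by asking for $\E_pf$ up to error $\tau$, for functions $f:\cS_n\to[-1,1]$. The following bound transfers the classical argument for sparse parities \cite{BFJ94,FOS08} to rankings, using the disjoint transpositions of \cite{LM18,MW22}.

\begin{proposition}\label{prop:sq}
Let $d=\lfloor n/2\rfloor$ and $r=\lfloor\log_2k\rfloor+1\le d$. Suppose that an algorithm making $N$ queries of tolerance $\tau$ learns every mixture of $k$ Plackett--Luce models to total variation distance $1/5$, with probability at least $2/3$. Then
\[
4N/\tau^2+1\ge\frac23\binom dr .
\]
\end{proposition}

\section{Discussion}\label{sec:discuss}

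We have shown that the distribution of a Mallows or Plackett--Luce mixture can be learned in quasi-polynomial time, with no identifiability condition and no assumption that the model is correct. The method applies to any further family of components for which an analogue of Theorem~\ref{thm:mallows} can be proved. The generalized Mallows and Thurstone models are natural candidates.

Our result does not supersede \cite{LM18,MW22} for fixed $k$, where those algorithms recover parameters in polynomial time. It also leaves three questions open. First, we use quasi-polynomially many observations, although polynomially many suffice if computation is free. Second, the output is known to be a mixture from the original family only in the setting of Corollary~\ref{cor:proper}. Third, Proposition~\ref{prop:sq} forces only the second power of the logarithm in the exponent, and it does not apply to Mallows mixtures. These may be learnable in time $\operatorname{poly}(n,k,1/\varepsilon)$.

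\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:fit}}

Take the union with the one-dimensional frame of the uniform distribution, and orthonormalize. Then $\tr A(\{\sigma\})>0$ for every $\sigma$. Let $D$ be the dimension, and let $\mathcal R$ be the set of matrices $(1-\eta)\rho+\eta I/D$ with $\rho$ positive semidefinite of trace one.

Draw $\sigma_1,\dots,\sigma_N$ from $p$. Let $\hat\rho$ maximize the concave function $\sum_i\log q_\rho(\sigma_i)$ over $\mathcal R$, and return $q=q_{\hat\rho}$. First-order optimality gives
\[
\frac1N\sum_{i=1}^N\frac{q_\rho(\sigma_i)}{q(\sigma_i)}\le1\qquad\text{for all }\rho\in\mathcal R .
\]

For $\rho\in\mathcal R$, the ratio $q_\rho(\sigma)/\tr A(\{\sigma\})$ lies in $[\eta/D,1]$ and is $1$-Lipschitz in $\rho$ in operator norm. Hence the functions $q_\rho/q_{\rho'}$, for $\rho,\rho'\in\mathcal R$, are bounded and Lipschitz in $(\rho,\rho')$ with constants $\operatorname{poly}(D/\eta)$. By Hoeffding's inequality and a net, $N=\operatorname{poly}(D/\eta)$ observations estimate all their means within $\eta$, with probability at least $1-\eta$.

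Every $q'\in\cQ$ is at most $q_\rho/(1-\eta)$ for some $\rho\in\mathcal R$. Therefore $\sum_\sigma pq'/q\le(1+\eta)/(1-\eta)\le1+4\eta$. With $g=\sqrt{pq'}$, we get
\[
H^2(g,q)\le\sum_\sigma\frac{(g-q)^2}{q}=\sum_\sigma\frac{pq'}{q}-2\sum_\sigma g+1\le H^2(p,q')+4\eta .
\]
Since $g$ lies between $p$ and $q'$ pointwise, $H(p,g)\le H(p,q')$. The triangle inequality completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:list}}

\paragraph{The inliers.}
Let $P_0$ be $\min\{P^*,P\}$, normalized. Then $P_0\le2P$ and $(\gamma/2)P_0\le p$. Draw $x_1,\dots,x_N$ from $p$, regard each as coming from $P_0$ with probability $\gamma/2$, and let $G$ index those that do. Let $\bar x$ be their mean, and put
\[
\alpha=\gamma/4,\qquad F(v)=\frac1{|G|^2}\sum_{i,j\in G}\ip{x_i-x_j}{v}^{2m}.
\]
By the bounded differences inequality, for some $N=e^{O(L^2)}$ the following hold with probability at least $1-e^{-m}$:
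\begin{itemize}
\item $|G|\ge\alpha N$ and $\|\bar x-\E_{P_0}X\|_1\le1$;
\item each of the $D^{2m}$ entries of the tensor defining $F$ is within $D^{-2m}$ of its population value under $P_0\otimes P_0$.
\end{itemize}
For monomials $u,u'$ of degree $m$, we have $\pm uu'\preceq(u^2+u'^2)/2\preceq1$. Also $P_0\otimes P_0\le4\,P\otimes P$. Hence $F\preceq4B^{2m}+1\le B_1^{2m}$, where $B_1=3B$.

\paragraph{Selecting pairs.}
Consider the convex set
\[
\cK=\Big\{W\in[0,1]^{N\times N}:\frac1{N^2}\sum_{i,j}W_{ij}\ip{x_i-x_j}{v}^{2m}\preceq B_1^{2m}\Big\}.
\]
It contains every $W\in[0,1]^{N\times N}$ supported on $G\times G$.

Put $T=\lceil8m/\alpha^2\rceil$. For $t=1,\dots,T$, let $W^{(t)}\in\cK$ maximize the sum of its entries subject to $W^{(t)}\le1-\sum_{t'<t}W^{(t')}$ entrywise. Let $W=\sum_tW^{(t)}$.

At each step, the restriction of the remainder to $G\times G$ is feasible. So each step has mass at least $\sum_{i,j\in G}(1-W_{ij})$, and the total mass is at most $N^2$. Therefore
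\begin{equation}\label{eq:pairs}
\sum_{i,j\in G}(1-W_{ij})\le\frac{N^2}{T},\qquad\frac1{N^2}\sum_{i,j}W_{ij}\ip{x_i-x_j}{v}^{2m}\le TB_1^{2m}\quad\text{for }v\in V .
\end{equation}

\paragraph{The list.}
For each $(i_1,\dots,i_m)\in[N]^m$, put $u_j=\prod_{r=1}^mW_{i_rj}$, and list $\hat\mu=\sum_ju_jx_j/\sum_ju_j$ if the denominator is nonzero. This takes time $e^{O(L^3)}$.

Let $d_j=|G|^{-1}\sum_{i\in G}W_{ij}$, and call $j$ \emph{bad} if $d_j<1/2$. For a uniformly random tuple in $G^m$, we have $\E u_j=d_j^m$. By \eqref{eq:pairs},
\[
\E\sum_{j\in G}(1-u_j)\le m\sum_{j\in G}(1-d_j)\le\frac{|G|}8,\qquad\E\sum_{j\text{ bad}}u_j\le2^{-m}N .
\]
By Markov's inequality, some tuple has $\sum_ju_j\ge\alpha N/2$ and $\sum_{j\text{ bad}}u_j\le4\cdot2^{-m}N$. Fix this tuple and $v\in V$, and put $\xi_j=|\ip{x_j-\bar x}{v}|\le n^2$.

The bad indices contribute at most $8n^22^{-m}/\alpha\le1$ to $\ip{\hat\mu-\bar x}{v}$. Every other $j$ satisfies
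\[
\xi_j^{2m}\le2d_j\xi_j^{2m}\le\frac{4^m}{|G|}\sum_{i\in G}W_{ij}\big(\ip{x_i-x_j}{v}^{2m}+\xi_i^{2m}\big).
\]
By Jensen's inequality, the average of $\xi_i^{2m}$ over $G$ is at most $F(v)\le B_1^{2m}$. Together with \eqref{eq:pairs}, this gives
\[
\frac1N\sum_{j\text{ not bad}}\xi_j^{2m}\le\frac{2T}{\alpha}(2B_1)^{2m}.
\]
The normalized weights are at most $2/(\alpha N)$. By H\"older's inequality, these indices contribute at most $2B_1(4T/\alpha^2)^{1/(2m)}\lesssim B$.

Finally, $|\ip{\bar x-\E_{P_0}X}{v}|\le1$. Since $P_0\le2P$, Jensen's inequality gives $|\ip{\E_{P_0}X-\E_PX}{v}|\le(2B^{2m})^{1/(2m)}$. Adding the four bounds proves the claim.\qed

\subsection{Proof of Lemma~\ref{lem:cat}}

Encode $(Z_1,\dots,Z_d)\sim P$ by the vector $X$ of indicators $\1\{Z_j=a\}$. Its mean $\mu$ is the concatenation of the $\mu_j$. For a concatenation $s$ of distributions, $H^2(\mu,s)=\sum_jH^2(\mu_j,s_j)$.

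Suppose that we know $s$ and $R\ge1$ with $H^2(\mu,s)\le R$. Put $V=V(s,10R)$. We show how to improve $s$.

\paragraph{The moment certificate.}
Since $\mu_i\le2s_i+2(\sqrt{\mu_i}-\sqrt{s_i})^2$ for every coordinate $i$, we have $\sum_i\mu_iv_i^2\preceq22R$ in degree $2$.

Write $\ip{X-X'}{v}=\sum_j\xi_j$, where the terms $\xi_j=v_{j,Z_j}-v_{j,Z'_j}$ are independent and symmetric. We have $\xi_j^2\preceq2v_{j,Z_j}^2+2v_{j,Z_j'}^2\preceq4$. So, in degree $2r$,
\[
\sum_j\E\xi_j^{2r}\preceq4^{r-1}\sum_j\E\xi_j^2\preceq4^{r-1}\cdot88R\le(88R)^r .
\]
Expand $\E(\sum_j\xi_j)^{2m}$ according to the partition of the $2m$ factors into blocks with equal index. Only partitions into even blocks contribute, and there are at most $(2m)^{2m}$ of them. Allowing different blocks to share an index only adds sums of squares. Multiplying the bounds above gives
\[
\E\ip{X-X'}{v}^{2m}\preceq(2m)^{2m}(88R)^m .
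\]
Proposition~\ref{prop:list} now yields a list containing $\hat\mu$ with $\|\hat\mu-\mu\|_V\le B'\triangleq Cm\sqrt R$.

\paragraph{Contraction.}
For each listed $\hat\mu$, find a concatenation of distributions $s'$ with
\[
H^2(s',s)\le R,\qquad\|s'-\hat\mu\|_V\le B',
\]
if one exists. This is a convex problem, and for the good $\hat\mu$ it is satisfied by $\mu$. In that case $H^2(\mu,s')\le4R$ and $\|\mu-s'\|_V\le2B'$.

Define $v_i=(\sqrt{\mu_i}-\sqrt{s_i'})/(\sqrt{\mu_i}+\sqrt{s_i'})\in[-1,1]$, with $0/0=0$. Then
\[
\sum_is_iv_i^2\le2\sum_i\mu_iv_i^2+2R\le2H^2(\mu,s')+2R\le10R .
\]
So $v\in V$, and $H^2(\mu,s')=\ip{\mu-s'}{v}\le2Cm\sqrt R$. This is at most $R/2$ whenever $R\ge16C^2m^2$.

Start from uniform distributions and $R=2n$, and repeat on every branch with fresh observations, halving $R$ each time. After $O(L)$ rounds, $R\lesssim m^2$. Each round multiplies the size of the list by $e^{O(L^3)}$, and only one call per round needs to succeed.\qed

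\subsection{Basic facts about the Mallows model}\label{sec:facts}

Relabel the items so that the center is the identity, and let $\sigma\sim M(\id,\phi)$. The following facts are standard.

\begin{enumerate}
\item[(F1)] Given a prefix of the ranking, the remaining items follow the Mallows model with the induced center. The next item is the $j$th smallest of them with probability proportional to $\phi^{j-1}$.
\item[(F2)] The ranking can be generated by repeated insertion \cite{DPR04}: for $a=1,\dots,n$, independently insert $a$ ahead of exactly $j\in\{0,\dots,a-1\}$ of the earlier items, with probability proportional to $\phi^j$.
\item[(F3)] The relative orders of disjoint intervals of items are independent Mallows permutations. Indeed, given the set of positions of an interval, its number of inversions with outside items does not depend on its internal order.
\item[(F4)] The set of the top $r$ items equals a given $r$-set $S$ with probability proportional to $\prod_{a\in S}\phi^a$. Indeed, there are $\sum_{a\in S}a-r(r+1)/2$ inversions between $S$ and its complement.
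\item[(F5)] $\p\{|\sigma(a)-a|\ge r\}\le2\phi^r/(1-\phi)$ \cite[Lemma 17]{BM09}.
\item[(F6)] For $d\ge1$ and $\phi<1$, the probability that $\sigma(a)<\sigma(a+d)$ is $\chi(d)=\frac{d+1}{1-\phi^{d+1}}-\frac d{1-\phi^d}$ \cite{Mal57}.
\end{enumerate}

Changing $\phi$ to $\phi'$ changes each step in (F2) by at most $\sum_{j<n}|\phi^j-\phi'^j|\le n^2|\phi-\phi'|$ in total variation. Hence $\TV(M(\pi,\phi),M(\pi,\phi'))\le n^3|\phi-\phi'|$, which justifies the rounding in Section~\ref{sec:mallows}.

\subsection{Proof of Lemma~\ref{lem:pos}}

We may assume that $\pi=\id$.

\paragraph{Part (a).}
We first show that the position vector of a Mallows permutation of $b$ items is $O(b)$-subgaussian. By (F4), the indicator vector of the top $r$ items consists of independent Bernoulli variables conditioned on their sum. It is therefore negatively associated \cite{JP83}. So for coefficients of one sign, the moment generating function of a linear form is at most that for independent variables with the same marginals. Hoeffding's lemma, applied to the positive and negative parts of the coefficients, shows that this vector is $O(1)$-subgaussian. The position vector is a constant minus a sum of $b$ such vectors, and the claim follows from the triangle inequality.

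Now put $b=\min\{n,\lceil CL/\beta\rceil\}$. Since $\beta\lesssim L$, we have $b\lesssim L\kappa/\beta$. If $b=n$, take $Y=\sigma$. Otherwise, cut $[n]$ into consecutive intervals $I_r$ of length $b$, the last possibly shorter. Put $I_r^+=I_{r-1}\cup I_r\cup I_{r+1}$, and define
\[
Y_a=\min I_r^+-1+\sigma\|_{I_r^+}(a)\qquad\text{for }a\in I_r .
\]
By (F5) and $1-\phi\ge\delta$, all items are displaced by less than $b/2$ with probability at least $1-1/(4n^2)$. On this event no pair at distance $b$ or more is inverted, so $Y=\sigma$.

By (F3), each block $(Y_a)_{a\in I_r}$ is $O(b)$-subgaussian, and the blocks with $r$ in one residue class modulo $3$ are independent. Their concatenation is thus $O(b)$-subgaussian. Summing over the three classes proves (a).

\paragraph{Part (b).}
By (F6),
\[
\psi(j)=1+\sum_{d=1}^{j-1}\chi(d)+\sum_{d=1}^{n-j}(1-\chi(d)),\qquad\text{so}\qquad\psi(j+1)-\psi(j)=\chi(j)+\chi(n-j)-1 .
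\]
Let $u(z)=z\coth z$. Since $x/(1-e^{-\beta x})=x/2+u(\beta x/2)/\beta$, we have
\[
\chi(d)-\frac12=\frac12\int_d^{d+1}u'(\beta x/2)\,dx .
\]
The function $u'(z)=(\sinh2z-2z)/(2\sinh^2z)$ is positive and continuous for $z>0$. It is asymptotic to $2z/3$ at $0$ and tends to $1$ at infinity. Hence $\chi(d)-1/2\ge c\min\{1,\beta d\}$. As one of $j$ and $n-j$ is at least $n/2$, part (b) follows.\qed

\subsection{Proof of Lemma~\ref{lem:expand}}

Relabel so that $\hat\pi=\id$, and let $\mathcal I=\{(a,b):a<b,\ \pi(a)>\pi(b)\}$. Then
\[
\sqrt{P/Q}=e^g,\qquad g=\frac\beta2\sum_{(a,b)\in\mathcal I}s_{ab},
\]
where $s_{ab}=1$ if $b$ precedes $a$ in $\sigma$, and $s_{ab}=-1$ otherwise. We claim that
\begin{equation}\label{eq:mgf}
\E_Q\,e^{\pm6g}\le e^{C\Delta^2}.
\end{equation}
Granting this, take $F=\sum_{r<\ell}g^r/r!$. Then $|e^g-F|\le|g|^\ell e^{|g|}/\ell!\le2^{-\ell}e^{3|g|}$. So $\|F\sqrt Q-\sqrt P\|_2^2\le2\cdot4^{-\ell}e^{C\Delta^2}$, which proves the lemma.

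\paragraph{The inversion graph.}
Let $d_a^+$ and $d_a^-$ count the larger and the smaller items paired with $a$ in $\mathcal I$, and put $d_a=d_a^++d_a^-$. Since $\pi(a)=a+d_a^+-d_a^-$, we recover the classical identity
\begin{equation}\label{eq:spearman}
\sum_{(a,b)\in\mathcal I}(b-a)=\sum_aa\,(a-\pi(a))=\frac12\|\pi-\id\|_2^2 .
\end{equation}
The left side is at least $\frac12\sum_a(d_a^+)^2$, and at least $\frac12\sum_a(d_a^-)^2$. Hence $\beta^2\sum_ad_a^2\le4\Delta^2$.

Call $a$ \emph{heavy} if $\beta d_a>1/800$. The pairs that contain a heavy item contribute at most
\[
3\beta\sum_{a\text{ heavy}}d_a\le2400\,\beta^2\sum_ad_a^2\lesssim\Delta^2
\]
to $|6g|$, whatever $\sigma$ is. Let $\mathcal I'$ consist of the other pairs, with degrees $d'_a\le1/(800\beta)$. Define
\[
e_a=\sum_{b:(a,b)\in\mathcal I'}\min\{1,\beta(b-a)\}\le d_a',\qquad z_a=(\beta d_a')^2+\beta e_a .
\]
Then $z_a\le1/400$, and $\sum_az_a\le5\Delta^2$ by \eqref{eq:spearman}.

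\paragraph{A supermartingale.}
Reveal $\sigma\sim Q$ from the top. At a given step, let $S$ be the set of remaining items, and let $\iota$ be the next item, with conditional law $\omega$. Let $y$ be the sum of $s_{ab}$ over the pairs in $\mathcal I'$ that join $\iota$ to another item of $S$. These are exactly the pairs decided at this step, and $|y|\le d'_\iota$.

By (F1), for $a<b$ in $S$ we have $0\le\omega(a)-\omega(b)\le\omega(a)(1-\phi^{b-a})$. With expectations conditional on the past,
\[
|\E y|=\sum_{(a,b)\in\mathcal I',\ a,b\in S}(\omega(a)-\omega(b))\le\E e_\iota .
\]
Put $w=\pm3\beta y-20z_\iota$. Then $w\le1$, so $e^w\le1+w+w^2$. Also $w^2\le18(\beta d'_\iota)^2+800z_\iota^2$ and $800z_\iota^2\le2z_\iota$. Therefore
\[
\E e^w\le1+\E\big[3\beta e_\iota+18(\beta d_\iota')^2-18z_\iota\big]\le1 .
\]
Multiply over the $n$ steps. Every item is revealed exactly once, so the terms $z_\iota$ add up to the constant $\sum_az_a$. We obtain $\E_Q\exp(\pm3\beta\sum_{\mathcal I'}s_{ab})\le e^{100\Delta^2}$, which proves \eqref{eq:mgf}.\qed

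\subsection{Proofs for the Plackett--Luce model}

The model $\PL(\theta)$ ranks the items by independent exponential clocks with rates $\theta_a$. Consequently, the relative orders of disjoint sets are independent, and each follows the Plackett--Luce model with the restricted weights.

\subsubsection{Proof of Lemma~\ref{lem:layer}}

Let $\hat r_{ab}$ be the fraction of observations in which $a$ precedes $b$. With probability at least $0.995$, every $\hat r_{ab}$ is within $0.01$ of $\theta_a/(\theta_a+\theta_b)$.

Build the layers in order. Among the remaining items, choose $a_j$ with $\hat r_{a_jb}\ge0.49$ for all other remaining $b$; the heaviest item qualifies. Let $J_j$ consist of $a_j$ and the remaining $b$ with $\hat r_{a_jb}\le0.7$. The ratio $\theta_b/\theta_{a_j}$ then lies in $[29/71,\,52/48]$ for $b\in J_j$, and is at most $31/69$ for the items left over. This gives the first two conditions.

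Let $Z_j=\sigma\|_{U_j}(a_j)$. Under $P$,
\[
\E Z_j=1+\sum_{b\in U_j\setminus\{a_j\}}\frac{\theta_b}{\theta_{a_j}+\theta_b}\le g_j,
\]
so $\p\{Z_j>4g_j\}\le1/4$. During each of the first $\lfloor g_j/10\rfloor$ choices from $U_j$, the remaining weight is at least $0.89\,g_j\theta_{a_j}$. So $\p\{Z_j\le g_j/10\}\le0.1/0.89<1/4$.

Under $P^*$, both probabilities are at most $0.255$. Let $\hat g_j$ be the median of $Z_j$ over an odd number $O(L)$ of fresh observations. By Hoeffding's inequality, the third condition holds for all $j$ with probability at least $0.995$.\qed

\subsubsection{Proof of Lemma~\ref{lem:rep}}

Call the $\tau_j$ draws from $x_j$ \emph{epoch $j$}. We compare with an ideal process that has the same epochs. In epoch $j$, it draws proportionally to $\theta$ from the set of items that lie in $J_j\cup J_{j+1}\cup\cdots$ or have not yet appeared. After the last epoch, it draws from the unseen items until none remain. Whenever the ideal process produces a new item, that item is chosen proportionally to $\theta$ among all unseen items. So its order of first appearance has law $P$.

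An item of $J_j$ has probability at least $0.4/g_j$ under $x_j$, and $\tau_j\ge Kg_j/10$. Under $\nu$, except with probability $ne^{-K/25}$, every item therefore appears in the epoch of its own layer.

An item in a layer beyond $U_j$ has weight at most $2^{-K}\theta_{a_j}$. So if all items of the earlier layers have appeared, an ideal draw in epoch $j$ is within total variation distance $n2^{-K}$ of $x_j$. There are at most $Kn^2$ draws. Coupling them one at a time, the two rankings agree except with probability $ne^{-K/25}+Kn^32^{-K}\le\gamma^2$.\qed

\subsubsection{Proof of Lemma~\ref{lem:window}}

\paragraph{Cells.}
Let $h_j$ be the largest power of two not exceeding $\max\{1,\hat g_j/K\}$. Then
\begin{equation}\label{eq:tau}
\tau_j\le2K^2h_j .
\end{equation}
Assign the items of $U_j$ independently and uniformly to $h_j$ \emph{cells} $U_{j,y}$, indexed by the vertices $y$ of the hypercube of dimension $\log_2h_j$. Put $u_{j,y}=h_jx_j(U_{j,y})$. These numbers average to $1$ over $y$.

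If $h_j>1$, then $h_j\le4g_j/K$, so $h_jx_j(a)\le4.4/K$ for every item $a$. By the Chernoff bound, all $u_{j,y}$ lie in $[1/2,2]$ with probability at least $0.99$. We assume this from now on.

\paragraph{Independent statistics.}
We extract the following statistics from a ranking.
\begin{itemize}
\item Type $0$: for each cell, its top item. Under $P$, the law $\lambda_{j,y}$ of this item is $x_j$ conditioned on $U_{j,y}$.
\item Type $i\ge1$: for each hypercube edge $\{y,y'\}$ in direction $i$, which of the two cells contains the top item of their union. It is $U_{j,y}$ with probability $r_{j,yy'}=u_{j,y}/(u_{j,y}+u_{j,y'})$.
\end{itemize}
Fix a type and a residue of $j$ modulo $K$. The corresponding statistics depend on disjoint sets of items. Under $P$ they therefore form a product distribution, on alphabets of total size at most $n$. Being $\gamma$-present is preserved under maps, so Lemma~\ref{lem:cat} applies.

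There are $O(L^2)$ choices of type and residue. Taking all combinations of entries from their lists gives $e^{O(L^6)}$ candidates. With probability at least $0.99$, one of them satisfies
\begin{equation}\label{eq:stats}
\sum_j\epsilon_j\lesssim L^4,\qquad\text{where}\quad\epsilon_j\triangleq\sum_yH^2(\lambda_{j,y},\hat\lambda_{j,y})+\sum_{\{y,y'\}}(r_{j,yy'}-\hat r_{j,yy'})^2 .
\end{equation}
Here and below, $\{y,y'\}$ ranges over hypercube edges.

\paragraph{Assembling a window.}
Fix $j$ and omit it from the notation. Among vectors in $[1/2,2]^h$ with average $1$, let $\hat u$ minimize the convex function
\[
\sum_{\{y,y'\}}\big(\hat u_y-\hat r_{yy'}(\hat u_y+\hat u_{y'})\big)^2 .
\]
Define $\hat x(a)=\hat u_y\hat\lambda_y(a)/h$ for $a$ in cell $y$.

The true vector $u$ is feasible, with value at most $16\epsilon$. Since $\hat u_y+\hat u_{y'}\ge1$, the ratios $\tilde r_{yy'}=\hat u_y/(\hat u_y+\hat u_{y'})$ satisfy $\sum(\tilde r_{yy'}-\hat r_{yy'})^2\le16\epsilon$. Hence $\sum(\tilde r_{yy'}-r_{yy'})^2\le25\epsilon$.

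Put $\zeta_y=\hat u_y/u_y\in[1/4,4]$. Then $\log\zeta_y-\log\zeta_{y'}$ is the difference between the log-odds of $\tilde r_{yy'}$ and $r_{yy'}$, both of which lie in $[1/5,4/5]$. So $|\zeta_y-\zeta_{y'}|\lesssim|\tilde r_{yy'}-r_{yy'}|$.

The $u$-weighted mean of $\zeta$ is $1$. With $\bar\zeta$ the unweighted mean, the Poincar\'e inequality on the hypercube gives
\[
H^2(u,\hat u)\le\sum_yu_y(\zeta_y-1)^2\le2\sum_y(\zeta_y-\bar\zeta)^2\le\sum_{\{y,y'\}}(\zeta_y-\zeta_{y'})^2\lesssim\epsilon .
\]
By the triangle inequality,
\[
h\,H^2(x,\hat x)\le2H^2(u,\hat u)+2\sum_yu_yH^2(\lambda_y,\hat\lambda_y)\lesssim\epsilon .
\]
Summing over $j$ and using \eqref{eq:tau} and \eqref{eq:stats} proves the lemma.\qed

\subsection{Proof of Proposition~\ref{prop:sq}}

Encode $x\in\{\pm1\}^d$ by the ranking that places items $2j-1$ and $2j$ in positions $2j-1$ and $2j$, in the order specified by $x_j$. If $n$ is odd, item $n$ comes last.

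Give pair $j$ the weights $t^{2j}(1,1)$, $t^{2j}(1,t)$ or $t^{2j}(t,1)$, and give an unpaired item the weight $t^{2d+2}$. Letting $t\to0$ shows that the uniform distribution on any subcube is a limit of Plackett--Luce models.

For $S\subset[d]$ with $|S|=r$, let $p_S$ be uniform on $\{x:\prod_{j\in S}x_j=1\}$. It is a mixture of $2^{r-1}\le k$ subcube distributions. So there is a Plackett--Luce $k$-mixture $\cM_S$ with $\TV(\cM_S,p_S)\le\min\{\tau/4,\,0.01\}$. Distinct $p_S$ are at total variation distance $1/2$, so no output is within $1/5$ of two different $\cM_S$.

Answer each query $f$ by its mean under the uniform distribution on $\{\pm1\}^d$. This mean differs from $\E_{p_S}f$ by the Fourier coefficient $\hat f(S)$, so the answer is valid for $\cM_S$ unless $|\hat f(S)|>\tau/2$. By Parseval's identity, each query excludes at most $4/\tau^2$ sets. Let the oracle for $\cM_S$ give this answer whenever it is valid. Then for each value of its random seed, the algorithm succeeds on at most $4N/\tau^2+1$ sets $S$. Averaging over $S$ and the seed proves the claim.\qed

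\begin{thebibliography}{DKKPP22}

\bibitem[ABSV14]{ABSV14} P.~Awasthi, A.~Blum, O.~Sheffet, and A.~Vijayaraghavan. Learning mixtures of ranking models. In \emph{NeurIPS}, 2014.

\bibitem[BB18]{BB18} Y.~Baraud and L.~Birg\'e. Rho-estimators revisited: general theory and applications. \emph{Ann. Statist.}, 46(6B), 2018.

\bibitem[BFJ+94]{BFJ94} A.~Blum, M.~Furst, J.~Jackson, M.~Kearns, Y.~Mansour, and S.~Rudich. Weakly learning DNF and characterizing statistical query learning using Fourier analysis. In \emph{STOC}, 1994.

\bibitem[BM09]{BM09} M.~Braverman and E.~Mossel. Sorting from noisy information. arXiv:0910.1191, 2009.

\bibitem[CDKL15]{CDKL15} F.~Chierichetti, A.~Dasgupta, R.~Kumar, and S.~Lattanzi. On learning mixture models for permutations. In \emph{ITCS}, 2015.

\bibitem[CLM20]{CLM20} S.~Chen, J.~Li, and A.~Moitra. Efficiently learning structured distributions from untrusted batches. In \emph{STOC}, 2020.

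\bibitem[CSV17]{CSV17} M.~Charikar, J.~Steinhardt, and G.~Valiant. Learning from untrusted data. In \emph{STOC}, 2017.

\bibitem[DHPT25]{DHPT25} I.~Diakonikolas, S.~B. Hopkins, A.~Pensia, and S.~Tiegel. SoS certifiability of subgaussian distributions and its algorithmic applications. In \emph{STOC}, 2025. arXiv:2410.21194.

\bibitem[DK20]{DK20} I.~Diakonikolas and D.~M. Kane. Small covers for near-zero sets of polynomials and learning latent variable models. In \emph{FOCS}, 2020.

\bibitem[DKKPP22]{DKKPP22} I.~Diakonikolas, D.~M. Kane, S.~Karmalkar, A.~Pensia, and T.~Pittas. List-decodable sparse mean estimation via difference-of-pairs filtering. In \emph{NeurIPS}, 2022.

\bibitem[DKS18]{DKS18} I.~Diakonikolas, D.~M. Kane, and A.~Stewart. List-decodable robust mean estimation and learning mixtures of spherical Gaussians. In \emph{STOC}, 2018.

\bibitem[DOS18]{DOS18} A.~De, R.~O'Donnell, and R.~Servedio. Learning sparse mixtures of rankings from noisy information. arXiv:1811.01216, 2018.

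\bibitem[DPR04]{DPR04} J.-P. Doignon, A.~Peke\v{c}, and M.~Regenwetter. The repeated insertion model for rankings: missing link between two subset choice models. \emph{Psychometrika}, 69(1), 2004.

\bibitem[FOS08]{FOS08} J.~Feldman, R.~O'Donnell, and R.~Servedio. Learning mixtures of product distributions over discrete domains. \emph{SIAM J. Comput.}, 37(5), 2008.

\bibitem[GM08]{GM08} I.~C. Gormley and T.~B. Murphy. Exploring voting blocs within the Irish electorate: a mixture modeling approach. \emph{J. Amer. Statist. Assoc.}, 103(483), 2008.

\bibitem[JP83]{JP83} K.~Joag-Dev and F.~Proschan. Negative association of random variables with applications. \emph{Ann. Statist.}, 11(1), 1983.

\bibitem[KS17]{KS17} P.~K. Kothari and J.~Steinhardt. Better agnostic clustering via relaxed tensor norms. arXiv:1711.07465, 2017.

\bibitem[LM18]{LM18} A.~Liu and A.~Moitra. Efficiently learning mixtures of Mallows models. In \emph{FOCS}, 2018.

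\bibitem[Luc59]{Luc59} R.~D. Luce. \emph{Individual Choice Behavior}. Wiley, 1959.

\bibitem[Mal57]{Mal57} C.~L. Mallows. Non-null ranking models. I. \emph{Biometrika}, 44, 1957.

\bibitem[Mar95]{Mar95} J.~I. Marden. \emph{Analyzing and Modeling Rank Data}. Chapman and Hall, 1995.

\bibitem[MW22]{MW22} C.~Mao and Y.~Wu. Learning mixtures of permutations: groups of pairwise comparisons and combinatorial method of moments. \emph{Ann. Statist.}, 50(4), 2022. arXiv:2009.06784.

\bibitem[NZ23]{NZ23} D.~Nguyen and A.~Y. Zhang. Efficient and accurate learning of mixtures of Plackett--Luce models. In \emph{AAAI}, 2023.

\bibitem[Pla75]{Pla75} R.~L. Plackett. The analysis of permutations. \emph{Applied Statistics}, 24(2), 1975.

\bibitem[RC21]{RC21} A.~Rudi and C.~Ciliberto. PSD representations for effective probability models. In \emph{NeurIPS}, 2021.

\bibitem[ZPX16]{ZPX16} Z.~Zhao, P.~Piech, and L.~Xia. Learning mixtures of Plackett--Luce models. In \emph{ICML}, 2016.

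\bibitem[ZZLL22]{ZZLL22} X.~Zhang, X.~Zhang, P.-L. Loh, and Y.~Liang. On the identifiability of mixtures of ranking models. arXiv:2201.13132, 2022.

\end{thebibliography}
\end{document}
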